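\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\CD{{\cal D}}
\def\CI{{\cal I}}
\def\Dim{{\rm Dim}}
\def\fd{{\rm fd}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\Spec{{\rm Spec}\,}
\def\add{{\rm add}}
\def\N{\mathbb{N}}
\def\Gm{\mathfrak{m}}
\def\Gn{\mathfrak{n}}
\def\Gp{\mathfrak{p}}
\def\Gq{\mathfrak{q}}
\def\Ga{\mathfrak{a}}
\def\d{\delta}
\def\e{\varepsilon}
\def\ra{\rightarrow}
\def\t{\otimes}
\def\hR{\widehat{R}}

\begin{document}

\title{The inequality of Bernstein, holonomic modules, and simplicity of rings of differential operators on affine algebras in prime characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
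Let $R$ be a finitely generated commutative algebra of Krull dimension $n$, with connected spectrum, over an {\em arbitrary} field of characteristic $p>0$, and let $\CD(R)$ be its ring of differential operators. We prove that the inequality of Bernstein, $\Dim(M)\geq n$, holds for all nonzero finitely generated $\CD(R)$-modules {\em if and only if} the ring $\CD(R)$ is simple. If it is simple, then its filter dimension is $1$ (for $n\geq 1$), holonomic modules have finite length, and the dimensions of modules fill the interval $[n,2n]$. If it is not, then it has a simple module of dimension at most $n-1$, and this bound is sharp. For an $F$-split algebra over a perfect field, the inequality holds exactly when the algebra is strongly $F$-regular and has finite $F$-representation type. In particular, the inequality {\em fails} for some strongly $F$-regular rings. It holds for every affine direct summand of a smooth affine domain. A conjecture of Smith and Van den Bergh on direct summands is proved for $F$-split affine algebras and disproved in general.

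$${\bf Contents}$$
\begin{enumerate}
\item Introduction.
\item The canonical filtration on $\CD(R)$.
\item Small simple modules over a non-simple ring $\CD(R)$.
\item Semilinear operators and the dimension of $\CD(R)$.
\item Filter dimension and the inequality of Bernstein for a simple ring $\CD(R)$.
\item Holonomic modules and finite length.
\item Finite $F$-representation type and direct summands.
\item Three examples.
\end{enumerate}
\end{abstract}

\section{Introduction}

In this paper $K$ is a field of characteristic $p>0$, $P_m=K[x_1,\ldots,x_m]$, and $\t=\t_K$. An {\em affine algebra} is a nonzero finitely generated commutative $K$-algebra. The letter $R$ denotes an affine algebra, $n$ its Krull dimension, and $\CD=\CD(R)$ its ring of $K$-linear differential operators. Modules are left modules, and ideals of $\CD$ are two-sided.

In characteristic zero, Bernstein \cite{Ber} showed that a nonzero finitely generated module over the $n$th Weyl algebra has dimension at least $n$. In characteristic $p$ the ring $\CD(P_n)$ is not finitely generated, and the Gelfand-Kirillov dimension is the wrong invariant. Bavula \cite{Bav} measured growth instead by the {\em canonical filtration} $\{F_i\}$, where $F_i$ is spanned by the operators $x^\alpha\partial^{[\beta]}$ with $|\alpha|+|\beta|\leq i$, and $\partial^{[\beta]}$ is a divided power. For a module $M$ generated by a finite dimensional subspace $M_0$, he put
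$$\Dim(M):=\inf\{r\in\mathbb{R}\,|\,\dim_K(F_iM_0)\leq i^r\ {\rm for}\ i\gg0\}.$$

\begin{theorem}\label{Bavthm}
{\rm \cite[Theorem 4.3]{Bav}} Every nonzero finitely generated $\CD(P_n)$-module $M$ satisfies $\Dim(M)\geq n$.
\end{theorem}

An extension to smooth affine varieties is announced in \cite{Bav}, and Lyubeznik \cite{Lyu} gave a shorter proof for $P_n$. For singular algebras, the strongest earlier result known to us is due to \`Alvarez Montaner, Hern\'andez, Jeffries, N\'u\~nez-Betancourt, Teixeira and Witt.

\begin{theorem}\label{AHJthm}
{\rm \cite{AHJ}} Let $K$ be perfect, and let $R$ be graded, strongly $F$-regular and of finite $F$-representation type (FFRT). Then every nonzero $\CD(R)$-module has dimension at least $n$, and holonomic modules have finite length.
\end{theorem}

It is also shown in \cite{AHJ} that the conclusions there need not all hold if strong $F$-regularity or FFRT is dropped. Jeffries and Lieberman \cite{JL} gave a sufficient condition for the inequality for graded algebras in characteristic zero.

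{\bf A necessary and sufficient condition}. We determine all affine algebras in prime characteristic for which the inequality holds. A presentation $R=P_m/I$ induces a filtration $\{F_i\}$ on $\CD(R)$ from the canonical one. The resulting dimension does not depend on the presentation, and for graded algebras it is the dimension used in \cite{AHJ} (Section \ref{SecFil}).

\begin{theorem}\label{main}
Let $K$ be an arbitrary field of characteristic $p>0$, and let $R$ be an affine algebra of Krull dimension $n$ with connected spectrum.
\begin{enumerate}
\item {\rm (Theorem \ref{Bineq})} If $\CD(R)$ is simple, then there is $\e>0$ such that
$$\dim_K(F_iy)\geq\e\, i^n,\qquad i\geq1,$$
for every nonzero element $y$ of every $\CD(R)$-module.
\item {\rm (Theorem \ref{small})} If $\CD(R)$ is not simple, then there is a simple $\CD(R)$-module $M=\CD(R)y$ with $\dim_K(F_iy)=O(i^{n-1})$.
\end{enumerate}
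Thus $\Dim(M)\geq n$ for all nonzero finitely generated $\CD(R)$-modules $M$ if and only if $\CD(R)$ is simple.
\end{theorem}

The algebra $R$ is not assumed to be graded, reduced or $F$-split. Connectedness costs nothing, since $\CD(R'\times R'')=\CD(R')\times\CD(R'')$. The infimum of the dimensions of nonzero finitely generated modules is called the {\em holonomic number} in \cite{Bav}. By Theorem \ref{main} it {\em never} lies strictly between $n-1$ and $n$. The value $n-1$ occurs for each $n\geq 1$ (Section \ref{SecEx}).

{\bf The filter dimension}. For a simple filtered algebra, the {\em return function} $\nu(i)$ is the least $j$ such that $1\in F_j\d F_j$ for all $0\neq\d\in F_i$. The {\em filter dimension} $\fd$ is its degree of growth. The proof of Theorem \ref{Bavthm} rests on the equality $\fd(\CD(P_n))=1$. In the graded setting of \cite{AHJ,JL}, a linear bound on $\nu$ is called {\em linear simplicity} and is treated as a strengthening of simplicity. In characteristic $p$ the two properties coincide.

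\begin{itemize}
\item (Theorem \ref{linear}) {\em If $\CD(R)$ is simple, then $\nu(i)=O(i)$.}
\item (Theorems \ref{dimD} and \ref{range}) {\em For every affine algebra, $\Dim(\CD(R))=2n$, and each real number in $[n,2n]$ is the dimension of a cyclic module.} For $R=P_n$ the second assertion is \cite[Theorem 9.11]{Bav}.
\item (Theorem \ref{length}) {\em If $\Spec R$ is connected, then all holonomic modules, in the sense of \cite{Lyu}, have finite length if and only if $\CD(R)$ is simple.}
\end{itemize}

{\bf Finite $F$-representation type}. Smith and Van den Bergh \cite[Theorem 4.2.1]{SVdB} proved that a complete local or graded strongly $F$-regular ring with FFRT has a simple ring of differential operators. We prove this for affine algebras, together with the converse. So for $F$-split algebras the grading in Theorem \ref{AHJthm} can be removed, and the other two conditions on $R$ are necessary.

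\begin{theorem}\label{mainF}
Let $K$ be perfect, and let $R$ be $F$-split with connected spectrum. The inequality of Bernstein holds for $\CD(R)$ if and only if $R$ is strongly $F$-regular and has FFRT.
\end{theorem}

This follows from Theorems \ref{main} and \ref{Fsplit}. A criterion that does not assume $F$-splitting is Theorem \ref{mult}.

{\bf Direct summands}. Conjecture 1.2 of \cite{SVdB} states that if an inclusion of algebras $R\subseteq S$ splits over $R$ and $\CD(S)$ is simple, then $\CD(R)$ is simple. It is proved there for graded direct summands of polynomial rings over perfect fields of characteristic $p$.

\begin{itemize}
\item (Theorem \ref{summand}) {\em The conjecture holds for affine algebras over a perfect field of characteristic $p$ whenever $R$ is $F$-split.} Without $F$-splitting it is false (Section \ref{SecEx}).
\item (Corollary \ref{smooth}) {\em Over any field of characteristic $p$, the inequality of Bernstein holds for every affine direct summand of a smooth affine domain.}
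\end{itemize}

{\bf The method}. Simplicity of $\CD$ yields an identity $1=\sum u_jv_j$, where, roughly, the $u_j$ multiply degrees by $p$ and the $v_j$ divide them by $p$. Iterating this identity carries every nonzero operator, at linear cost, to a nonzero element of one fixed finite dimensional space. For $P_n$ the identity is the one behind Frobenius descent (see \cite{Haa}). The contraction of degrees by $p^{-1}$-linear maps is an idea of Anderson \cite{And}, developed by Blickle \cite{Bli}. In the non-simple case, the small module is built as a union of simple modules over the rings $\End_{KR^{p^e}}(R)$.

Our arguments say nothing about characteristic zero. They also do not give the exact holonomic number when $\CD(R)$ is not simple.

\section{The canonical filtration on $\CD(R)$}\label{SecFil}

In this section $K$ is arbitrary. Fix a presentation $R=P_m/I$ with $m\geq1$, and write $x_j$ also for the image of $x_j$ in $R$. Let $\deg r$ be the least degree of a polynomial representing $r\in R$, with $\deg0=0$, and put $R_j:=\{r\,|\,\deg r\leq j\}$. For functions of $i\geq1$, the notation $f\asymp g$ means that $f/g$ lies between two positive constants. Thus $\dim_KR_i\asymp i^n$.

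The letter $q$ always means $p^e$. For $\alpha\in\N^m$, we write $\alpha<q$ if all coordinates of $\alpha$ are less than $q$.

{\bf The rings $\CD_e$}. Put
$$Z_e:=K[x_1^q,\ldots,x_m^q]\subseteq R,\qquad \CD_e:=\End_{Z_e}(R).$$
The algebra $Z_e$ contains all $q$th powers, and $R$ is generated over it by the $x^\alpha$ with $\alpha<q$. So $\CD_e$ is a finitely generated module over its central subalgebra $Z_e$. Since $({\rm ad}\,x_j)^q={\rm ad}\,x_j^q$, operators of order less than $q$ lie in $\CD_e$, and elements of $\CD_e$ have order less than $mq$. Hence
$$R=\CD_0\subseteq\CD_1\subseteq\cdots,\qquad \CD=\bigcup_{e\geq0}\CD_e.$$

{\it Definition}. Let $F_i=F_i(R)$ be the space of operators on $R$ induced by those elements of $F_i(P_m)$ that preserve $I$. We call $\{F_i\}$ the {\bf canonical filtration} of $\CD(R)$, and define $\Dim$ from it as in the Introduction.

Clearly $F_0=K$, $F_iF_j\subseteq F_{i+j}$, $R_i\subseteq F_i$ and $F_iR_j\subseteq R_{i+j}$. Elements of $F_i$ have order at most $i$, so $F_i\subseteq\CD_e$ for $i<q$.

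\begin{lemma}\label{filt}
\begin{enumerate}
\item If $\d\in\CD_e$, $N\in\N$, and $\deg\d(x^\alpha)\leq Nq$ for all $\alpha<q$, then $\d\in F_{(N+2m)q}$. In particular, $\CD=\bigcup_iF_i$.
\item $\dim_KF_i=O(i^{2n})$.
\item If $\{F_i'\}$ comes from another presentation of $R$, then $F_i\subseteq F'_{Ci}$ for some constant $C$ and all $i$.
\item For a field extension $K'/K$, one has $F_i(K'\t R)=K'\t F_i(R)$. Hence $\CD(K'\t R)=K'\t\CD(R)$, where on the left the operators are $K'$-linear.
\end{enumerate}
\end{lemma}

{\it Proof}. 1. Lift $\d(x^\alpha)$ to a polynomial $h_\alpha$ of degree at most $Nq$. Define polynomials $g_\beta$, $\beta<q$, recursively by
$$h_\alpha=\sum_{\beta\leq\alpha}\binom{\alpha}{\beta}g_\beta x^{\alpha-\beta},\qquad\alpha<q.$$
By induction, $\deg g_\beta\leq Nq+|\beta|$. The operator $\sum_{\beta<q}g_\beta\partial^{[\beta]}$ therefore lies in $F_{(N+2m)q}(P_m)$. It commutes with all $x_j^q$ and sends $x^\alpha$ to $h_\alpha$. So it lifts $\d$, and in particular it preserves $I$.

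2. For $i\geq1$ choose $q$ with $i<q\leq pi$. An element of $F_i\subseteq\CD_e$ is determined by its restriction $R_{mq}\ra R_{(m+1)q}$.

3. Let $y_1,\ldots,y_{m'}$ be the other generators, with degree function $\deg'$. There is $a\in\N$ with $\deg\leq a\deg'$ and $\deg'\leq a\deg$. If $\d\in F_i$ and $i<q\leq pi$, then $\deg'\d(y^\alpha)\leq a(am'+1)q$ for $\alpha<q$. Now apply statement 1 to the second presentation.

4. The space $F_i(R)$ is the image in $\End_K(R)$ of the kernel of the map $F_i(P_m)\ra\Hom_K(I,R)$. This kernel and this image commute with extension of scalars, because $K'\t\Hom_K(U,V)$ embeds in $\Hom_{K'}(K'\t U,K'\t V)$. $\Box$

{\it Remark}. Let $R$ be graded, and let the $x_j$ be homogeneous of degrees in $[1,w-1]$. The Bernstein filtration $\{B_i\}$ of \cite{AHJ,JL} is spanned by the homogeneous operators of degree $g$ and order $k$ with $g+wk\leq i$. A nonzero operator of order $k$ is nonzero on some product of at most $k$ generators, so $g\geq-(w-1)k$. Thus $k\leq i$ and $g\leq i$, and Lemma \ref{filt}.(1) gives $B_i\subseteq F_{Ci}$. Conversely, $F_i\subseteq B_{2wi}$. So the two filtrations give the same dimension.

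\section{Small simple modules over a non-simple ring $\CD(R)$}

In this section $K$ is arbitrary. Let $K'$ be its perfect closure and $R':=K'\t R$. Each element of $R'$ has a $p^e$th power in $R$ for some $e$, so $\Spec R'\ra\Spec R$ is a homeomorphism.

For large $e$ the algebra $Z_e$ is {\em reduced}. Indeed, it consists of $q$th powers of elements of $R'$, and for large $q$ every nilpotent element of $R'$ has zero $q$th power.

\begin{lemma}\label{ideal}
Suppose that $\Spec R$ is connected and $\CD$ is not simple. Then some proper ideal $J$ of $\CD$ contains an element $c\in R$ that lies in no minimal prime of $R$.
\end{lemma}

{\it Proof}. For a minimal prime $\Gp$, let $\Gq(\Gp):=\ker(R\ra R_\Gp)$. This ideal has radical $\Gp$. It is a $\CD$-submodule of $R$, because $tr=0$ implies $t^q\d(r)=\d(t^qr)=0$ for $\d\in\CD_e$.

Suppose that $R$ has more than one minimal prime. By connectedness, $\Gp+\Gp'\neq R$ for two distinct ones. Then $\Ga:=\Gq(\Gp)+\Gq(\Gp')$ is a proper ideal contained in no minimal prime. Choose $c\in\Ga$ outside all minimal primes, and let $J$ be the annihilator of the $\CD$-module $R/\Ga$.

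Suppose that $\Gp$ is the only minimal prime and $\Gq(\Gp)\neq0$. Some $c\notin\Gp$ kills $\Gq(\Gp)$, and we let $J$ be the annihilator of this $\CD$-module.

In the remaining case, $\Gp$ is the only minimal prime and all elements outside it are non-zero-divisors. Let $J$ be any nonzero proper ideal of $\CD$. Choose $e$ so large that $J\cap\CD_e\neq0$ and $Z_e$ is reduced. Then $Z_e\cap\Gp=0$, so $Z_e$ is a domain over which $R$ and $\CD_e$ are torsion-free. Localizing $\CD_e$ at $Z_e\setminus\{0\}$ gives a full matrix algebra over a field. The localization of $J\cap\CD_e$ is a nonzero ideal of it, and so contains $1$. Hence $J$ contains a nonzero element $c\in Z_e$, and $c\notin\Gp$. $\Box$

\begin{corollary}\label{base}
The ring $\CD(R)$ is simple if and only if $\CD(R')$ is simple. In that case $\Spec R$ is connected.
\end{corollary}

{\it Proof}. A nonzero proper ideal $J$ of $\CD(R)$ gives the nonzero proper ideal $K'\t J$ of $\CD(R')$. Conversely, let $\CD(R)$ be simple. Idempotents of $R$ lie in every $Z_e$ and so are central in $\CD(R)$. Hence $\Spec R$ and $\Spec R'$ are connected. If $\CD(R')$ were not simple, Lemma \ref{ideal} would give a proper ideal $J'$ of $\CD(R')$ containing a non-nilpotent $c\in R'$. Some power of $c$ lies in $R$, so $J'\cap\CD(R)$ would be a nonzero proper ideal. $\Box$

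\begin{lemma}\label{bound}
Let $\Gn$ be a maximal ideal of $Z_e$, let $c\in R$, and let $S$ be a simple $\CD_e$-module with $\Gn S=0$ and $cS=0$. Then $\dim_KS\leq\dim_KR/(cR+\Gn R)$.
\end{lemma}

{\it Proof}. We first show that $S$ is a composition factor of the finite dimensional $\CD_e$-module $V:=R/\Gn R$. Evaluation at generators of the $Z_e$-module $R$ embeds $\CD_e$, as a left $\CD_e$-module, in some $R^{\oplus k}$. By the Artin-Rees lemma, $\CD_e\cap\Gn^NR^{\oplus k}\subseteq\Gn\CD_e$ for some $N$. As $S$ is a quotient of $\CD_e/\Gn\CD_e$, it is a subquotient of $(R/\Gn^NR)^{\oplus k}$. Since $Z_e$ is central in $\CD_e$, each $\Gn^jR/\Gn^{j+1}R$ is a quotient of a finite direct sum of copies of $V$. The claim follows from the Jordan-H\"older theorem.

Write $S=U/U'$ with submodules $U'\subset U\subseteq V$. Then $cU\subseteq U'$, and so
$$\dim_KS\leq\dim_KU/cU=\dim_K\ker(c|_U)\leq\dim_K\ker(c|_V)=\dim_KV/cV.\quad\Box$$

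\begin{theorem}\label{small}
Suppose that $\Spec R$ is connected and $\CD$ is not simple. Then $n\geq1$, and there is a simple $\CD$-module $M=\bigcup_eS_e$, where $S_0\subseteq S_1\subseteq\cdots$, each $S_e$ is a simple $\CD_e$-module, and $\dim_KS_e=O(q^{n-1})$. For $0\neq y\in S_0$ one has $\dim_K(F_iy)=O(i^{n-1})$.
\end{theorem}

{\it Proof}. Take $J$ and $c$ from Lemma \ref{ideal}. The ring $R/cR$ is nonzero and has Krull dimension at most $n-1$. Choose a maximal ideal $\Gm\supseteq J\cap R$ of $R$, and put $\Gm_e:=\Gm\cap Z_e$ and $J_e:=J\cap\CD_e$.

The annihilator of the finitely generated $Z_e$-module $\CD_e/J_e$ is $J\cap Z_e$, which lies in $\Gm_e$. By Nakayama's lemma, the finite dimensional algebra $\CD_e/(J_e+\Gm_e\CD_e)$ is nonzero. Let $\Sigma_e$ be the finite nonempty set of isomorphism classes of its simple modules.

For each $S\in\Sigma_{e+1}$, choose a simple $\CD_e$-submodule $S'$ of $S$. It is killed by $J_e$. If $z\in\Gm_e$, then $z^p\in\Gm_{e+1}$. So $z$ acts on $S'$ as a nilpotent $\CD_e$-endomorphism, that is, as zero. Thus $S'\in\Sigma_e$, and we have defined maps $\Sigma_{e+1}\ra\Sigma_e$.

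An inverse limit of finite nonempty sets is nonempty. So there are $S_e\in\Sigma_e$ and $\CD_e$-linear embeddings $S_e\ra S_{e+1}$ for all $e$. Their direct limit $M$ is a $\CD$-module. It is simple, since any nonzero element generates $S_e$ over $\CD_e$ for all large $e$.

If $\Gm$ has $\mu$ generators, then $\Gm^{\mu q}\subseteq\Gm_eR$. Lemma \ref{bound} and the Hilbert-Samuel polynomial of $R/cR$ give
$$\dim_KS_e\leq\dim_KR/(cR+\Gm^{\mu q})=O(q^{n-1}).$$
Finally, $F_iy\subseteq\CD_ey=S_e$ when $i<q\leq pi$. $\Box$

\section{Semilinear operators and the dimension of $\CD(R)$}\label{SecSemi}

In this section $K$ is {\em perfect}, except in Theorems \ref{dimD} and \ref{range}.

{\bf The sets $H_N(a,b)$}. For $a\in\N$, let ${}^aR$ be $R$ with the module structure $r\cdot y=r^{p^a}y$. It is generated by the $x^\alpha$ with $\alpha<p^a$. Put $H(a,b):=\Hom_R({}^aR,{}^bR)$. We regard its elements as additive maps $\phi:R\ra R$ satisfying
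$$\phi(r^{p^a}y)=r^{p^b}\phi(y),\qquad r,y\in R.$$
Thus $H(e,e)=\CD_e$ and $H(a,b)\subseteq H(a+1,b+1)$. For a real number $N\geq0$, let $H_N(a,b)$ consist of those $\phi\in H(a,b)$ for which
$$\deg\phi(y)\leq p^{b-a}\deg y+Np^b\qquad\mbox{for all }y\in R.$$

\begin{lemma}\label{rules}
\begin{enumerate}
\item $H(a,b)=\bigcup_NH_N(a,b)$.
\item $H_{N'}(b,c)\,H_N(a,b)\subseteq H_{N+N'}(a,c)$ and $H_N(a,b)\subseteq H_{N/p}(a+1,b+1)$.
\item $F_i\subseteq H_1(e,e)$ for $i<q$, and $H_N(e,e)\subseteq F_{(N+3m)q}$ for $N\in\N$.
\end{enumerate}
\end{lemma}

{\it Proof}. An element $y$ is a sum of terms $\lambda x^{p^a\gamma+\alpha}$ with $\lambda\in K$, $\alpha<p^a$ and $p^a|\gamma|\leq\deg y$. A map $\phi\in H(a,b)$ sends such a term to $\lambda^{p^{b-a}}x^{p^b\gamma}\phi(x^\alpha)$. There are only finitely many $\alpha$, and this proves statement 1. Statement 2 is immediate from the definition. Statement 3 follows from $F_iR_j\subseteq R_{i+j}$ and Lemma \ref{filt}.(1). $\Box$

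Given maps $u_1,\ldots,u_s,v_1,\ldots,v_s$ and a word $w=(j_1,\ldots,j_k)$ in $\{1,\ldots,s\}$, we write $|w|=k$ and
$$u_w:=u_{j_1}\cdots u_{j_k},\qquad v_w:=v_{j_k}\cdots v_{j_1}.$$

\begin{lemma}\label{words}
Let $u_j\in H_N(l,l+1)$ and $v_j\in H_N(l+1,l)$ for all $j$. For all $l'\geq l$ and all words $w$ of length $k$,
$$u_w\in H_{2N}(l',l'+k),\qquad v_w\in H_{2N}(l'+k,l').$$
If $\sum_ju_jv_j=1$, then $\sum_{|w|=k}u_wv_w=1$.
\end{lemma}

{\it Proof}. By Lemma \ref{rules}.(2), $u_j\in H_{N/p^t}(l'+t,l'+t+1)$ and $v_j\in H_{N/p^t}(l'+t+1,l'+t)$ for $t\geq0$. Compose these for $t=0,\ldots,k-1$, and use $\sum_tp^{-t}\leq2$. The last assertion follows by induction on $k$. $\Box$

The point is that the bound $2N$ {\em does not depend on the length of the word}.

{\bf Operators at a generic point}. Fix a minimal prime $\Gp$ of $R$ with $\dim R/\Gp=n$. Let $Q:=R_\Gp$, and let $L$ be its residue field. Since $K$ is perfect, $[L:L^q]=q^n$. Choose $l$ so that $z^{p^l}=0$ for all $z\in\Gp Q$. For $e\geq l$, the module ${}^eQ=({}^eR)_\Gp$ is then a vector space over $L$, and
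\begin{equation}\label{dimQ}
\dim_L({}^eQ)={\rm length}(Q)\cdot q^n.
\end{equation}
Each $\phi\in H(a,b)$ extends to $Q$ by the rule $\phi(y/t^{p^a})=\phi(y)/t^{p^b}$. This extension is compatible with composition and with the inclusions $H(a,b)\subseteq H(a+1,b+1)$.

\begin{lemma}\label{generic}
\begin{enumerate}
\item There are $u\in H(l,l+1)$ and $v\in H(l+1,l)$ with $uv\neq0$.
\item There is $C_0\in\N$ such that, for all $e\geq l$, the space $F_{C_0q}\cap\CD_e$ spans $\End_L({}^eQ)$ over $L$.
\end{enumerate}
\end{lemma}

{\it Proof}. Put $s:=p^n$. By (\ref{dimQ}), ${}^{l+1}Q\simeq({}^lQ)^{\oplus s}$. Clearing denominators, we obtain $R$-linear maps
$$(u_1,\ldots,u_s):({}^lR)^{\oplus s}\ra{}^{l+1}R,\qquad(v_1,\ldots,v_s):{}^{l+1}R\ra({}^lR)^{\oplus s}$$
that become bijective at $\Gp$. Their composite $\sum u_jv_j$ is bijective on $Q$, and statement 1 follows.

Let $e=l+k$. By induction on $k$, the $L$-linear maps
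$$(u_w)_{|w|=k}:({}^lQ)^{\oplus s^k}\ra{}^eQ,\qquad(v_w)_{|w|=k}:{}^eQ\ra({}^lQ)^{\oplus s^k}$$
are bijective. So $\End_L({}^eQ)$ is spanned by the maps $u_w\theta v_{w'}$, where $\theta$ runs through a spanning set of $\End_L({}^lQ)=H(l,l)_\Gp$. Take a finite spanning set inside $H(l,l)$. Choose $N\in\N$ so that this set lies in $H_N(l,l)$, and so that $u_j\in H_N(l,l+1)$ and $v_j\in H_N(l+1,l)$. By Lemmas \ref{rules} and \ref{words}, $u_w\theta v_{w'}\in H_{5N}(e,e)\subseteq F_{(5N+3m)q}$. $\Box$

A scalar $\lambda\in K$ acts on ${}^eQ$ as the element $\lambda^{1/q}$ of $L$. So a $K$-subspace of $\End_L({}^eQ)$, or of a direct sum of copies of ${}^eQ$, has $K$-dimension at least the $L$-dimension of its $L$-span.

\begin{theorem}\label{dimD}
For every affine algebra over an arbitrary field of characteristic $p$, one has $\dim_KF_i\asymp i^{2n}$. In particular, $\Dim(\CD)=2n$.
\end{theorem}

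{\it Proof}. By Lemma \ref{filt}.(4) we may assume that $K$ is perfect. Lemma \ref{generic}.(2) and (\ref{dimQ}) give $\dim_KF_{C_0q}\geq q^{2n}$ for $e\geq l$. The upper bound is Lemma \ref{filt}.(2). $\Box$

\begin{theorem}\label{range}
Let $K$ be an arbitrary field of characteristic $p$. For each real number $d\in[n,2n]$ there is a cyclic $\CD$-module $\CD y$ with $\dim_K(F_iy)\asymp i^d$.
\end{theorem}

{\it Proof}. For $n=0$ take the module $\CD$. Let $n\geq1$, and form $Q$ and $L$ from the algebra $R'=K'\t R$, where $K'$ is the perfect closure. As $L=L^p(x_1,\ldots,x_m)$, we may renumber so that $x_1,\ldots,x_n$ is a $p$-basis of $L$. The monomials $x^\alpha$ with $\alpha\in\N^n$ and $\alpha<q$ are then linearly independent over $L$ in ${}^eL$, and hence in ${}^eQ$ for $e\geq l$.

Put $r:=d-n$ and $k_t:=\lfloor r(t+1)\rfloor-\lfloor rt\rfloor\in\{0,\ldots,n\}$. Let $A\subseteq\N^n$ consist of those $\alpha$ such that, for every $t\geq0$ and every $j>k_t$, the digit of $p^t$ in the base $p$ expansion of $\alpha_j$ is zero. The set $A_e:=\{\alpha\in A\,|\,\alpha<q\}$ has $p^{\lfloor re\rfloor}$ elements, and reduction modulo $q$ maps $A$ onto $A_e$.

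Let $y:=(x^\alpha)_{\alpha\in A}$, an element of the product $\CD$-module $R^A$. The number $\dim_K(F_iy)$ is unchanged by extension of scalars, so we may now assume that $K$ is perfect. For $\d\in\CD_e$, the element $\d y$ is determined by the $\d(x^\alpha)$ with $\alpha\in A_e$. So for $i<q\leq pi$,
$$\dim_K(F_iy)\leq|A_e|\dim_KR_{(n+1)q}=O(i^{d}).$$
On the other hand, the map $\End_L({}^eQ)\ra({}^eQ)^{A_e}$, $\theta\mapsto(\theta(x^\alpha))_\alpha$, is onto. Lemma \ref{generic}.(2) now gives $\dim_K(F_{C_0q}y)\geq|A_e|q^n\geq q^d/p$ for $e\geq l$. $\Box$

\section{Filter dimension and the inequality of Bernstein for a simple ring $\CD(R)$}

In this section $K$ is arbitrary unless we say otherwise, and $\CD$ is {\em simple}. The first lemma is a case of \cite[Lemma 2.1]{Bav}; we recall its proof.

\begin{lemma}\label{finite}
The return function $\nu$ of $\CD$ takes finite values.
\end{lemma}

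{\it Proof}. The centre $Z$ of $\CD$ is a field contained in $\End_R(R)=R$. It embeds in a residue field of $R$ at a maximal ideal, so $\dim_KZ<\infty$. Let $\theta_1,\ldots,\theta_h$ be a $Z$-basis of $ZF_i$. The bimodule $\CD$ is simple, with endomorphism ring $Z$. By the density theorem there are finitely many $a_{jk},b_{jk}\in\CD$ such that $\sum_ka_{jk}\theta_tb_{jk}$ equals $1$ for $t=j$ and $0$ for $t\neq j$. If $\theta=\sum z_t\theta_t$ with $z_t\in Z$ and $z_j\neq0$, then $1=\sum_kz_j^{-1}a_{jk}\theta b_{jk}$. So $\nu(i)\leq i'$ as soon as $F_{i'}$ contains all $Za_{jk}$ and all $b_{jk}$. $\Box$

When $K$ is perfect, let $\CI$ be the set of finite sums of products $uv$ with $u\in\bigcup_lH(l,l+1)$ and $v\in\bigcup_lH(l+1,l)$. Both unions are increasing and are stable under composition with $\CD$. So $\CI$ is an {\em ideal} of $\CD$, whether or not $\CD$ is simple. It is nonzero by Lemma \ref{generic}.(1). Together with Lemma \ref{rules}, this proves the next statement.

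\begin{proposition}\label{unity}
If $K$ is perfect and $\CD$ is simple, then for some $l,N,s\in\N$,
\begin{equation}\label{one}
1=\sum_{j=1}^su_jv_j,\qquad u_j\in H_N(l,l+1),\quad v_j\in H_N(l+1,l).
\end{equation}
\end{proposition}

\begin{theorem}\label{linear}
If $\CD$ is simple, then there is $C\in\N$ such that $1\in F_{Ci}\,\d\,F_{Ci}$ for all $i\geq0$ and all $0\neq\d\in F_i$.
\end{theorem}

{\it Proof}. Whether $1$ lies in $F_j\d F_j$ is unaffected by extension of scalars. So by Corollary \ref{base} and Lemma \ref{filt}.(4) we may assume that $K$ is perfect. Fix an identity (\ref{one}), and put $i_0:=(4N+1+3m)p^l$. By Lemma \ref{finite} we can choose $l'\geq l$ with $p^{l'}>\nu(i_0)$. None of these choices depends on $\d$.

The case $i=0$ is trivial. Let $0\neq\d\in F_i$ with $i\geq1$, and choose $e$ with $i<p^e\leq pi$. All words below have length $e$. By Lemma \ref{words},
$$\d=\sum_{w,w'}u_w\,(v_w\d u_{w'})\,v_{w'}.$$
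Hence $\theta:=v_w\d u_{w'}\neq0$ for some $w$ and $w'$, which we fix. Since $\d\in H_1(l+e,l+e)$, Lemmas \ref{rules} and \ref{words} give
$$\theta\in H_{4N+1}(l,l)\subseteq F_{i_0}.$$
Therefore $1=\sum_ka_k\theta b_k$ with $a_k,b_k\in F_{\nu(i_0)}\subseteq H_1(l',l')$. Insert this in the middle of the identity $1=\sum_{|z|=e}u_zv_z$:
$$1=\sum_{z,k}(u_za_kv_w)\,\d\,(u_{w'}b_kv_z).$$
By the same two lemmas, both bracketed operators lie in
$$H_{4N+1}(l'+e,l'+e)\subseteq F_{(4N+1+3m)p^{l'+e}}.$$
As $p^e\leq pi$, we can take $C:=(4N+1+3m)p^{l'+1}$. $\Box$

The passage from Theorem \ref{linear} to the inequality is Joseph's argument for the Weyl algebra, in the form given in \cite[Theorem 3.1]{Bav}.

\begin{theorem}\label{Bineq}
{\rm ({\bf The inequality of Bernstein})} If $\CD$ is simple, then there is $\e>0$ such that $\dim_K(F_iy)\geq\e i^n$ whenever $y$ is a nonzero element of a $\CD_e$-module and $1\leq i<p^e$. For a nonzero element of a $\CD$-module, the bound therefore holds for all $i\geq1$.
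\end{theorem}

{\it Proof}. Let $C$ be as in Theorem \ref{linear}, and put $j:=\lfloor i/(C+1)\rfloor$. If $0\neq\d\in F_j$, then $y\in F_{Cj}\d F_{Cj}y$, so $\d F_{Cj}y\neq0$. Thus $F_j$ embeds in $\Hom_K(F_{Cj}y,F_iy)$, and
$$(\dim_KF_iy)^2\geq\dim_KF_j.$$
By Theorem \ref{dimD}, there is $\e_0>0$ with $\dim_KF_j\geq\e_0(j+1)^{2n}$ for all $j\geq0$. Since $j+1>i/(C+1)$, we can take $\e:=\sqrt{\e_0}\,(C+1)^{-n}$. $\Box$

Theorems \ref{small} and \ref{Bineq} together prove Theorem \ref{main}.

\begin{corollary}
If $\CD$ is simple, then the set of dimensions of nonzero finitely generated $\CD$-modules is exactly $[n,2n]$. If also $n\geq1$, then $\fd(\CD)=1$.
\end{corollary}

{\it Proof}. The first assertion follows from Theorems \ref{dimD}, \ref{range} and \ref{Bineq}. Theorem \ref{linear} gives $\fd(\CD)\leq1$. The previous proof, applied to $1\in R$, shows that $F_i$ embeds in $\Hom_K(R_{\nu(i)},R_{\nu(i)+i})$. As $\dim_KF_i\asymp i^{2n}$, this excludes $\nu(i)=o(i)$. $\Box$

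\section{Holonomic modules and finite length}

In this section $K$ is arbitrary. We use Lyubeznik's form \cite{Lyu} of Bavula's definition, which does not require finite generation.

{\it Definition}. A $\CD$-module $M$ is {\bf holonomic} if it is an ascending union of finite dimensional subspaces $M_i$, $i\geq0$, such that $F_iM_j\subseteq M_{i+j}$ and $\dim_KM_i\leq\lambda i^n$ for $i\gg0$. We call $\lambda$ a {\em bound} for $M$.

The module $R$ is holonomic. Subquotients and finite direct sums of holonomic modules are holonomic, with the obvious bounds. The first half of the next proof follows \cite[Theorem 9.2]{Bav}.

\begin{theorem}\label{length}
Let $\Spec R$ be connected. If $\CD$ is simple, then a holonomic module with bound $\lambda$ has length at most $\lambda/\e$, where $\e$ is as in Theorem \ref{Bineq}. If $\CD$ is not simple, then there is a holonomic module of infinite length.
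\end{theorem}

{\it Proof}. Let $\CD$ be simple, and let $0=M^0\subset\cdots\subset M^t\subseteq M$ be a strict chain of submodules. Pick $y_j\in M^j\setminus M^{j-1}$, and choose $k$ so that $M_k$ contains all $y_j$. The image of $F_iy_j\subseteq M_{i+k}\cap M^j$ in $M^j/M^{j-1}$ has dimension at least $\e i^n$. So $t\e i^n\leq\dim_KM_{i+k}\leq\lambda(i+k)^n$ for large $i$, and $t\leq\lambda/\e$.

If $\CD$ is not simple, take $\CD y$ from Theorem \ref{small}. The direct sum of countably many copies of $\CD y$ is holonomic with respect to $M_i:=\bigoplus_{k=0}^iF_{i-k}y$. $\Box$

{\bf Localization and local cohomology}. If $M$ is a $\CD$-module and $f\in R$, then $M_f$ is a $\CD$-module by the rule $\d(y/f^q)=\d(y)/f^q$ for $\d\in\CD_e$ and $e\gg0$. The \v{C}ech complex then makes each local cohomology module $H^j_\Ga(M)$ a $\CD$-module. The filtration used below goes back to Bernstein; compare \cite{Lyu,AHJ}.

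\begin{corollary}\label{loc}
If $M$ is holonomic with bound $\lambda$, then $M_f$ is holonomic with bound $\lambda(1+\deg f)^n$. If $\CD$ is simple, then $M_f$ and all $H^j_\Ga(M)$ have finite length over $\CD$ and finitely many associated primes over $R$.
\end{corollary}

{\it Proof}. Put $d:=\deg f$ and $\widetilde M_j:=f^{-j}M_{(d+1)j}$. These spaces ascend and exhaust $M_f$. For $\d\in F_i$, define $\d_0:=\d$ and $\d_{t+1}:=\d_tf-f\d_t$. Then $\d_t\in F_{i+td}$ and $\d_{i+1}=0$. On $M_f$ the binomial formula gives
$$\d f^{-j}=f^{-i-j}\sum_{t=0}^i\binom{-j}{t}f^{i-t}\d_t,$$
and $f^{i-t}\d_t\in F_{(d+1)i}$. Hence $F_i\widetilde M_j\subseteq\widetilde M_{i+j}$, which proves the first assertion.

By the \v{C}ech complex, the modules $H^j_\Ga(M)$ are holonomic, so Theorem \ref{length} applies. Finally, for any ideal $\Gp$, the elements of a $\CD$-module killed by a power of $\Gp$ form a $\CD$-submodule. So a simple $\CD$-module has only one associated prime. $\Box$

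\section{Finite $F$-representation type and direct summands}

In this section $K$ is {\em perfect}, except in Corollary \ref{smooth}. We write $\add(W)$ for the class of direct summands of finite direct sums of copies of a module $W$.

{\it Definition}. The algebra $R$ is {\bf $F$-split} if $\phi(1)=1$ for some $\phi\in H(1,0)$. It is {\bf strongly $F$-regular} if it is reduced and, for each $c$ outside all minimal primes, $\phi(c)=1$ for some $e$ and some $\phi\in H(e,0)$. It has {\bf FFRT} if there is a finitely generated $R$-module $W$ with ${}^eR\in\add(W)$ for all $e$.

For a complete local ring, the last condition says that only finitely many indecomposable modules occur as summands of the ${}^eR$. This is the original definition in \cite{SVdB}. A graded algebra with FFRT in the graded sense of \cite{SVdB} also has FFRT in our sense.

\begin{proposition}\label{nec}
If $\CD$ is simple, then $R$ has FFRT, and for each $0\neq c\in R$ there is $\d\in\CD$ with $\d(c)=1$.
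\end{proposition}

{\it Proof}. By (\ref{one}) and Lemma \ref{words}, the identity of ${}^{l+k}R$ is the sum of the maps $u_wv_w$ with $|w|=k$. Each of these factors through ${}^lR$. So ${}^{l+k}R\in\add({}^lR)$, and we can take $W:=\bigoplus_{e\leq l}{}^eR$. Next write $1=\sum a_kcb_k$ with $a_k,b_k\in\CD$, and put $r_k:=b_k(1)\in R$. Then $\d:=\sum a_kr_k$ sends $c$ to $1$. $\Box$

In the next proof, the deduction of strong $F$-regularity is due to Smith \cite{Smi}. The implication $3\Rightarrow1$ is a global form of \cite[Theorem 4.2.1]{SVdB}.

\begin{theorem}\label{Fsplit}
Let $R$ be $F$-split with connected spectrum. The following are equivalent.
\begin{enumerate}
\item $\CD$ is simple.
\item $R$ is strongly $F$-regular and has FFRT.
\item $R$ is strongly $F$-regular, and its completion $\hR_\Gm$ has FFRT for each maximal ideal $\Gm$.
\end{enumerate}
\end{theorem}

{\it Proof}. $1\Rightarrow2$. An $F$-split ring is reduced. Let $\phi\in H(1,0)$ satisfy $\phi(1)=1$. If $\d\in\CD_e$ and $\d(c)=1$, then $\phi^e\d\in H(e,0)$ sends $c$ to $1$. Now use Proposition \ref{nec}.

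$2\Rightarrow3$. This holds because ${}^eR\t_R\hR_\Gm={}^e\hR_\Gm$.

$3\Rightarrow1$. We first show that $1\in\CI$. Fix $\Gm$. By $F$-splitting, ${}^e\hR_\Gm$ is a summand of ${}^{e+1}\hR_\Gm$. Only finitely many indecomposable summands occur, so ${}^{e+1}\hR_\Gm\in\add({}^e\hR_\Gm)$ for some $e$. Consider the composition map
$$H(e,e+1)\t_RH(e+1,e)\ra H(e+1,e+1).$$
It commutes with completion, and after completion at $\Gm$ its image contains the identity. By faithful flatness, its image contains $r\cdot{\rm id}$ for some $r\notin\Gm$. This means that $r^{p^{e+1}}\in\CI$. So the ideal $\CI\cap R$ of $R$ lies in no maximal ideal, and an identity (\ref{one}) holds.

Let $c\in R$ lie in no minimal prime, and choose $\phi\in H(e,0)$ with $\phi(c)=1$. The map $\Phi(y):=y^{p^e}$ lies in $H(0,e)$, and $\phi c\Phi=1$. Hence
$$1=\sum_{|w|=e}(u_w\phi)\,c\,(\Phi v_w),$$
where $u_w\phi$ and $\Phi v_w$ lie in $H(l+e,l+e)\subseteq\CD$. So no proper ideal contains $c$. By Lemma \ref{ideal}, $\CD$ is simple. $\Box$

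Without $F$-splitting, the criterion involves the multiplicities of the summands.

\begin{theorem}\label{mult}
Let $K$ be algebraically closed and $\Spec R$ connected. Then $\CD$ is simple if and only if there is $\e'>0$ such that, for all $e$ and all maximal ideals $\Gm$, each indecomposable summand of ${}^e\hR_\Gm$ occurs at least $\e'p^{en}$ times.
\end{theorem}

{\it Proof}. The $R$-algebra $\CD_e=\End_R({}^eR)$ is a finitely generated $R$-module. So its simple modules are those of the algebras $\End_{\hR_\Gm}({}^e\hR_\Gm)$, as $\Gm$ varies. Suppose that the distinct indecomposable summands of ${}^e\hR_\Gm$ have multiplicities $a_1,\ldots,a_t$. Then the quotient of this algebra by its radical is $\prod_jM_{a_j}(K)$. Thus the multiplicities are precisely the dimensions of the simple $\CD_e$-modules. If $\CD$ is simple, they are at least $\e(q-1)^n$ for $e\geq1$, by Theorem \ref{Bineq}. Otherwise Theorem \ref{small} supplies multiplicities that are $O(q^{n-1})$. $\Box$

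{\bf Direct summands}. For graded algebras, FFRT descends to direct summands by a bound on the degrees of generators \cite[Proposition 3.1.6]{SVdB}. Lemma \ref{words} supplies such a bound without a grading. The operator $\rho\d|_R$ below is the one used in \cite{Smi}.

\begin{theorem}\label{summand}
Let $R\subseteq S$ be affine algebras, and let $\rho:S\ra R$ be an $R$-linear map with $\rho(1)=1$. Suppose that $\CD(S)$ is simple. Then $R$ has FFRT and is a simple $\CD(R)$-module. If $R$ is $F$-split, which is automatic when $S$ is, then $\CD(R)$ is simple.
\end{theorem}

{\it Proof}. Choose generators of $S$ that include $x_1,\ldots,x_m$, and take an identity (\ref{one}) for $S$. Let $W$ be the $R$-submodule of ${}^lS$ generated by the elements of degree at most $(m+2N)p^l$. It is finitely generated.

The $R$-module ${}^{l+k}R$ is generated by monomials $x^\alpha$ of degree at most $mp^{l+k}$. For $|w|=k$, Lemma \ref{words} gives
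$$\deg v_w(x^\alpha)\leq p^{-k}\cdot mp^{l+k}+2Np^l=(m+2N)p^l.$$
So $v_w$ maps ${}^{l+k}R$ into $W$. The identity of ${}^{l+k}R$ is the sum of the $R$-linear composites
$${}^{l+k}R\stackrel{v_w}{\longrightarrow}W\stackrel{u_w}{\longrightarrow}{}^{l+k}S\stackrel{\rho}{\longrightarrow}{}^{l+k}R.$$
Hence ${}^{l+k}R\in\add(W)$ for all $k$, and $R$ has FFRT.

Let $0\neq c\in R$. By Proposition \ref{nec}, $\d(c)=1$ for some $\d\in\CD(S)$. The operator $\rho\d|_R\in\CD(R)$ also sends $c$ to $1$, so $R$ is a simple $\CD(R)$-module. If $\phi$ is an $F$-splitting of $S$, then $\rho\phi|_R$ is one of $R$.

If $R$ is $F$-split, it is now strongly $F$-regular, as in the proof of $1\Rightarrow2$ above. Its spectrum is connected because that of $S$ is. So Theorem \ref{Fsplit} applies. $\Box$

\begin{corollary}\label{smooth}
Let $K$ be an arbitrary field of characteristic $p$. Let $R$ be an affine subalgebra of a smooth affine domain $S$, and suppose that $R$ is a direct summand of $S$ as an $R$-module. Then $\CD(R)$ is simple, the inequality of Bernstein holds for it, and its holonomic modules have finite length.
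\end{corollary}

{\it Proof}. By Corollary \ref{base}, it suffices to prove simplicity after passing to the perfect closure. Then $S$ is regular with connected spectrum. So it is strongly $F$-regular, and the modules ${}^eS$ are projective. Apply Theorem \ref{Fsplit} to $S$, and then Theorem \ref{summand}. $\Box$

\section{Three examples}\label{SecEx}

In this section $K$ is perfect.

{\bf The bound $n-1$ is sharp}. Let $n\geq1$ and $R=K[y,z]/(yz)\t P_{n-1}$. Its two minimal primes are $\CD$-submodules of $R$, so $\CD$ is not simple by Proposition \ref{nec}. Theorem \ref{small} gives a module of dimension at most $n-1$. On the other hand, $F_i(P_{n-1})\subseteq F_i(R)$. So every nonzero finitely generated $\CD$-module has dimension at least $n-1$, by Theorem \ref{Bavthm}. The holonomic number is therefore exactly $n-1$.

{\bf A strongly $F$-regular ring for which the inequality fails}. Singh and Swanson \cite{SS} proved that the hypersurface
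$$R=K[r,s,t,u,v,w,x,y,z]/(su^2x^2+sv^2y^2+tuxvy+rw^2z^2)$$
is an $F$-regular unique factorization domain, and that $H^3_{(x,y,z)}(R)$ has infinitely many associated primes. Being Gorenstein, $R$ is strongly $F$-regular. Takagi and Takahashi \cite[Remark 3.4]{TT} observed that it does not have FFRT. By Corollary \ref{loc}, the ring $\CD(R)$ is not simple. By Theorem \ref{small}, it has a simple module of dimension at most $7$, although $n=8$.

{\bf $F$-splitting cannot be omitted from Theorem \ref{summand}}. Let
$$S=K[t^2,t^3,x,y,z]\subseteq K[t,x,y,z].$$
For $e\geq1$ put $T_e:=K[t^q,x^q,y^q,z^q]\subseteq S$. Then $T_{e+1}\subseteq Z_e(S)\subseteq T_e$, so $\CD(S)=\bigcup_e\End_{T_e}(S)$. The $T_1$-module $S$ is free of rank $p^4$, because $K[t^2,t^3]$ is torsion-free of rank $p$ over $K[t^p]$. Hence $\CD(S)\simeq M_{p^4}(\CD(T_1))$, which is simple since $T_1$ is a polynomial algebra.

Give $t,x$ weight $1$ and $y,z$ weight $-1$. Let $R$ be the weight zero part of $S$. It is an affine algebra and a direct summand of $S$. It is spanned by the monomials $t^ax^by^cz^d$ with $a+b=c+d$ and $a\neq1$. Let $\Gm$ be the ideal spanned by those other than $1$.

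The ring $\overline R:=K[ty,tz,xy,xz]$ is a three-dimensional hypersurface, finite over $R$. So $H^1_\Gm(\overline R)=H^2_\Gm(\overline R)=0$. The quotient $\overline R/R$ has as a basis the weight zero monomials with $a=1$, and $R$ acts on it through the polynomial algebra $K[xy,xz]$. Replacing $t$ by $x$ identifies $\overline R/R$ with the ideal $(xy,xz)$ of that algebra. Therefore
$$H^2_\Gm(R)\simeq H^1_\Gm(\overline R/R)\simeq K.$$
So the infinite dimensional algebra $\CD(R)$ has a one-dimensional module, and it is not simple. This disproves \cite[Conjecture 1.2]{SVdB} in the generality in which it is stated.

By Theorem \ref{summand}, this algebra $R$ has FFRT and is a simple $\CD(R)$-module. So these two properties alone do not imply the inequality of Bernstein.

\end{document}
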